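\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Exact Regularity Threshold for a KAM Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the dyadic blocks of a Hamiltonian decay like $w(K)$, and let $\delta(K)$ be the smallest divisor of order $K$. We prove Kolmogorov's theorem whenever $K^2w(K)/\delta(K)^2$ is square summable over dyadic $K$. For every Diophantine frequency, this condition is also necessary for the torus to keep an $H^1$ parametrization or an absolutely continuous invariant measure. For the class of frequencies of exponent $\sigma>n-1$ and $w(K)=K^{-2\sigma-2}(\log\log K)^{-\beta}$, tori persist if $\beta>(n-1)/2$ and can be destroyed altogether if $\beta\le(n-1)/2$.
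\end{abstract}
\maketitle

\section{Introduction}
\subsection{Organization of the Paper}
\emph{Exactly how smooth must a Hamiltonian be for Kolmogorov's theorem to hold?}

Let $n\ge2$, and let $\omega\in\R^n$ satisfy
\begin{equation}\label{Dio}
|k\cdot\omega|\ge\gamma^{-1}|k|^{-\sigma},\qquad k\in\Z^n\setminus\{0\}.
\end{equation}
Given a Hamiltonian $h(x,y)$ on $\T^n\times\R^n$, put $\zeta_0(\theta)=(\theta,0)$, $\nabla_\omega=\omega\cdot\partial$ and
$$
e_0=X_h(\zeta_0)-\nabla_\omega\zeta_0,\qquad Q(x)=\partial_y^2h(x,0).
$$
Alazard and Shao \cite[Theorem 1.1]{AS} find an invariant torus of frequency $\omega$ near $\zeta_0$. They assume that $h$ has more than $4\sigma+7+n/2$ derivatives, that $e_0$ is of size $\gamma^{-4}$ in a high Sobolev norm, and that $Q$ is $\gamma^{-2}$-close to its invertible mean $\av Q$. We remove the closeness assumption on $Q$, measure $e_0$ in $L^2$, and lower the regularity of $h$ to the point where the theorem becomes false.

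Section \ref{Twist} shows on twist maps how small distortions accumulate until they break a circle. Section \ref{Quant} contains the estimates for a single change of variables, and Section \ref{Exist} iterates them to prove existence. Section \ref{Sharp} proves the converse statements. The arithmetic input is collected in Appendix \ref{Count}.

A \emph{weight} is a function $w:[1,\infty)\to(0,\infty)$ such that, for some $L$ and $C_w$,
\begin{equation}\label{Weight}
C_w^{-1}\lambda^{-L}\le w(\lambda K)/w(K)\le C_w\lambda^{-7/2},\qquad K,\lambda\ge1 .
\end{equation}
With $\Delta_j$ the Littlewood--Paley blocks on $\T^n\times\R^n$, the space $C^w_*$ is defined by the norm
$$
|f|_w=\sup_{j\ge0}|\Delta_jf|_{L^\infty}/w(2^j).
$$
For $w=K^{-\ell}$ it is the H\"older--Zygmund space $C^\ell_*$. For non-resonant $\omega$ we set
$$
\delta(K)=\min_{0<|k|\le K}|k\cdot\omega|,\qquad
a(K)=\frac{K^2w(K)}{\delta(K)^2},\qquad
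\Sigma(K)=\Big(\sum_{2^j\ge K}a(2^j)^2\Big)^{1/2},\qquad\Sigma=\Sigma(1).
$$

An \emph{$\omega$-torus} of $h$ is a map $u=(\varphi,\psi\circ\varphi)$ such that every curve $t\mapsto u(\theta+\omega t)$ is an orbit of $X_h$. Here $\varphi$ is a homeomorphism of $\T^n$ homotopic to the identity, and $\psi=c+\nabla S$ with $c\in\R^n$ and $S\in C^1(\T^n)$. Thus $u$ is a continuous solution of $X_h(u)=\nabla_\omega u$ whose image is a Lagrangian graph. We call $\varphi_*d\theta$ its invariant measure.

\begin{theorem}[Existence of Invariant Torus]\label{Thm1}
Assume $\Sigma<\infty$. Let $h=h_0(y)+f(x,y)$ with $h_0$ smooth, $f\in C^w_*$ and $\av Q$ invertible. Let $M$ bound $|\omega|$, $|\av Q^{-1}|$, $|f|_{C^3}$ and the derivatives of $h_0$ of orders $2$ to $\lceil L\rceil+4$. There are $c,C>0$, depending only on $n,L,C_w,M$, such that if
\begin{equation}\label{Small}
|f|_w\le\eps,\qquad\|e_0\|_{L^2}\le\eps w(K_0),\qquad\eps\Sigma(K_0)\le c
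\end{equation}
for some $\eps>0$ and some power of two $K_0\ge1$, then $h$ has an $\omega$-torus with
$$
\|u-\zeta_0\|_{H^1}+|u-\zeta_0|_{L^\infty}\le C\eps\Sigma(K_0).
$$
Moreover $\psi\in C^1$, $u\in W^{1,p}$ for all $p<\infty$, and the invariant measure is equivalent to Lebesgue measure. If $\sum_ja(2^j)<\infty$, then $u$ is a $C^1$ embedding.
\end{theorem}

\begin{remark}\label{Rem}
If $\nabla h_0(0)=\omega$, the choice $K_0=1$ gives persistence as soon as $|f|_w\Sigma$ is small. With $h_0=0$ and $K_0$ large, the theorem applies to any $h\in C^w_*$ with $\av Q$ invertible and $\|e_0\|_{L^2}$ small. Under \eqref{Dio} and for $h\in C^{\ell}$, $\ell\ge4\sigma+4$, we may take $K_0^{\ell-2\sigma-2}\asymp\gamma^2$, and then $\|e_0\|_{L^2}\le c\gamma^{-4}$ suffices. This contains the existence statement of \cite[Theorem 1.1]{AS}. Hamiltonians defined only near $y=0$ are handled by a cut-off.
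\end{remark}

The condition $\Sigma<\infty$ is necessary for each individual Diophantine frequency and each weight. Write
$$
h_V(x,y)=\omega\cdot y+\tfrac12|y|^2-V(x).
$$

\begin{theorem}[Necessity of Square Summability]\label{Thm2}
Let $\omega$ satisfy \eqref{Dio} for some $\gamma,\sigma$, and let $w$ be a weight. The following are equivalent:
\begin{itemize}
\item[(a)] $\Sigma<\infty$;
\item[(b)] whenever $|V|_w$ is small enough, $h_V$ has an $\omega$-torus of class $H^1$;
\item[(c)] whenever $|V|_w$ is small enough, $h_V$ has an $\omega$-torus with absolutely continuous invariant measure.
\end{itemize}
\end{theorem}

For the Diophantine classes considered in \cite{AS}, the same condition decides whether the torus survives at all.

\begin{theorem}[Exact Threshold]\label{Thm3}
Let $n\ge2$, $\sigma>n-1$ and
$$
w(K)=K^{-2\sigma-2}\big(\log\log(K+e^e)\big)^{-\beta}.
$$
\begin{itemize}
\item[(i)] If $\beta>(n-1)/2$, then $\Sigma\le C(n,\sigma,\beta)\gamma^2$ for every $\omega$ satisfying \eqref{Dio}. So Theorem \ref{Thm1} applies, and the $\omega$-torus of a non-degenerate $h_0$ persists under all perturbations with $|f|_w\le c\gamma^{-2}$.
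\item[(ii)] If $\beta\le(n-1)/2$, there are $\omega$ satisfying \eqref{Dio} for some $\gamma$, an analytic $h_0$ with positive definite Hessian on a ball $B$ around $0$ and $\nabla h_0(0)=\omega$, and $C^\infty$ functions $f$ with $|f|_w$ arbitrarily small, such that $h_0+f$ has no $\omega$-torus in $\T^n\times B$. For $n\ge3$ one can take $h_0+f=h_V$ and $B=\R^n$.
\end{itemize}
\end{theorem}

\begin{remark}
For $\sigma=n-1$ and $w=K^{-2n}(\log 2K)^{-\beta}$ one has $a(2^j)\asymp j^{-\beta}$, so the threshold is $\beta=1/2$. In that case we prove sharpness only in the sense of Theorem \ref{Thm2}. We do not characterize, frequency by frequency, the survival of a merely continuous $\omega$-torus. When $2\sigma+2$ is an integer, our counterexamples concern Zygmund type norms and not the classical $C^{2\sigma+2}$ norm. Higher regularity of $u$ and the translated conjugacy theorem of \cite{AS} are not discussed.
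\end{remark}

\subsection{A Brief Review of History}
Finitely differentiable KAM theory began with Moser \cite{Mos}. P\"oschel \cite{Pos80} and Salamon \cite{Sal} reached $C^\ell$ with $\ell>2\sigma+2$; see \cite{Bou} for the smallness condition $\gamma^{-2}$ in that range. Below $2\sigma+2$ the theorem fails, by work of Herman \cite{Her83} and Cheng--Wang \cite{CW}. For twist maps and rotation numbers of constant type, Herman \cite{Her86} reached the endpoint $C^3$.

In general dimension, the best results we know are due to Albrecht \cite{Alb} and Paulusch \cite{Pau} for $\sigma=n-1$, and to Tong--Li \cite{TL} for $\sigma>n-1$. They assume a Dini condition, which requires $\sum_j2^{(2\sigma+2)j}w(2^j)<\infty$. On the logarithmic scale this means an extra factor $(\log K)^{-\beta}$ with $\beta>1$. Theorem \ref{Thm3} gains on this in two ways: the series is replaced by the series of squares, and only the scales at which $\omega$ is nearly resonant contribute to it.

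Several of our tools are borrowed. The $L^2\to L^\infty$ small divisor estimate is R\"ussmann's \cite{Rus}. P\"oschel \cite{Pos21} combined it with $L^2$ norms and geometric scales to treat vector fields on the torus, under an $\ell^1$ condition on the blocks. The $\ell^2$ condition comes from the fact that $\partial\varphi$ behaves like a matrix valued Riesz product. The scalar dichotomy for such products is Zygmund's \cite{Zyg}, and square summable distortion is familiar in dimension one \cite{Car,Her86,KO,LW}.

The counterexamples use successive conjugations in the manner of \cite{AK}. Their last steps adapt the pendulum-and-bump mechanism of \cite{Her83,Mat88} and the obstruction for the strongly kicked standard map \cite{Mat84}. The extremal frequencies are supplied by a theorem of Roy \cite{Roy15,Roy16}. Unlike \cite{AS}, our proof is iterative.

\subsection{Notation and Convention}
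We write $\T^n=(\R/2\pi\Z)^n$. The mean of $g$ is $\av g$ or $\bar g$, and $\oint$ is the mean over an auxiliary angle $z$. Matrices and tensors carry the Euclidean norm. The projection on the Fourier modes $|k|\le K$ is $\Pi_K$, and $\nabla_\omega^{-1}$ discards the mean. By Dirichlet's theorem, $\delta(K)\le C|\omega|K^{1-n}$.

Put $f_K=\sum_{2^j\le K}\Delta_jf$. For dyadic $K\le K'$, \eqref{Weight} gives
\begin{equation}\label{Smooth}
|D^m(f_{K'}-f_K)|\le C_m|f|_ww(K)K'^m,\qquad|D^m(f-f_K)|\le C|f|_ww(K)K^m\quad(m\le3).
\end{equation}
Conversely, if $K_{j+1}\ge2K_j$ and $r\ge L+1$, then
\begin{equation}\label{Lac}
|D^mg_j|\le w(K_j)K_j^{\max(m,1)}\ \ (0\le m\le r)\quad\Longrightarrow\quad\Big|\sum_jg_j\Big|_w\le C,
\end{equation}
because $|\Delta_ig_j|\le Cw(2^i)\min(2^i/K_j,K_j/2^i)$. In particular $C^w_*$ is an algebra, locally stable under composition with smooth maps.

\section{Twist Map as Illustrative Model}\label{Twist}
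We prove here Theorem \ref{Thm3}(ii) for $n=2$, where the conjugacies can be written down explicitly. It suffices to take $\beta=1/2$. In this section angles are rescaled to have period $1$.

\subsection{Description of the Model}
Consider the twist map whose orbits solve
\begin{equation}\label{Std}
x_{l+1}-2x_l+x_{l-1}=V'(x_l).
\end{equation}
An \emph{$\alpha$-circle} is a continuous invariant graph with rotation number $\alpha$. We use two classical properties of its orbits \cite{MF}. They are ordered like the orbits of the rotation. They also minimize the action $\sum\big(\frac12(x_{l+1}-x_l)^2+V(x_l)\big)$ among finite segments with the same endpoints.

Choose $\alpha$ whose continued fraction denominators satisfy $q_{m+1}\asymp q_m^\sigma$. Then $(1,\alpha)$ satisfies \eqref{Dio}. Below, $p/q$ is a convergent with $\delta=q\alpha-p>0$, so that $\delta\asymp q^{-\sigma}$.

A smooth increasing circle diffeomorphism $\varphi$ parametrizes an $\alpha$-circle for the potential $V_\varphi$ of zero mean defined by
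$$
V_\varphi'(\varphi(\theta))=\varphi(\theta+\alpha)-2\varphi(\theta)+\varphi(\theta-\alpha).
$$
It is periodic, since the right-hand side is orthogonal to $\varphi'$. With $r=\lceil2\sigma\rceil+4$ and $N$ large depending on $\sigma$, put
$$
[\varphi]=|\varphi'|_{C^N}+|1/\varphi'|_{L^\infty},\qquad G=\varphi'\,\varphi'(\cdot+\alpha),\qquad\bar Q=\av{1/G},\qquad\chi=(1+\varphi'^{-2})^{-r/2}.
$$
The number $\bar Q\bar\chi$ is the factor by which the distortion of $\varphi$ amplifies a new perturbation.

\subsection{Accumulating Distortion}
\begin{lemma}\label{Kick2}
There are $\eta,C_1>0$ depending only on $\sigma$ with the following property. Let $0<t\le t_*<1$, let $q$ be large depending on $t_*$, and let $[\varphi]\le q^\eta$. Then there is $\varphi_+$ with $[\varphi_+]\le q^{C_1}$ and
\begin{gather*}
|\partial^m(V_{\varphi_+}-V_\varphi)|\le C(t_*)\Big(\frac t{\bar Q\bar\chi}+q^{-1/2}\Big)\delta^2q^{m-2},\qquad1\le m\le r,\\
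\bar Q_+/\bar Q=(1-t^2)^{-3/2}+O(q^{-1/2}),\qquad\av{\varphi_+'^2}/\av{\varphi'^2}=1+t^2/2+O(q^{-1/2}).
\end{gather*}
\end{lemma}
\begin{proof}
Solve the difference equations
\begin{gather*}
1+B_1(\cdot+\alpha)-B_1=\frac1{\bar QG},\qquad1+B_3-B_3(\cdot-\alpha)=\frac\chi{\bar\chi},\\
\frac12+B_1(\cdot+\alpha)+B_2(\cdot+\alpha)-B_2=\frac{B_3}{\bar QG},
\end{gather*}
choosing the mean of $B_3$ so that the last one is solvable. The solutions lose a number of derivatives depending only on $\sigma$, and their norms are polynomial in $[\varphi]$. Truncate their Fourier series at order $q$. For $N$ large and $\eta$ small this changes them by less than $\delta^2$ in $C^{r+2}$.

Let $\zeta(z)=t\sin(2\pi z)/2\pi$ and $z=q\theta$. Define $\varphi_+=\varphi\circ\Theta$, where
$$
\Theta_0=\theta+\frac{\zeta(z)}q,\qquad\Theta=\Theta_0+\frac\delta qB_1(\Theta_0)\zeta'(z)+\frac{\delta^2}qB_2(\Theta_0)\zeta''(z).
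$$
Then $\Theta'=1+t\cos2\pi z+O(\delta[\varphi]^C)$, and $[\varphi_+]\le q^{C_1}$ thanks to the truncation. The mean of a product $g(\theta)F(q\theta)$ differs from the product of the means by $O(|g'|_{L^\infty}|F|_{L^\infty}/q)$. This gives the last two assertions.

Write $\approx$ for equality up to a function whose $m$-th derivative is $O([\varphi]^C\delta^2q^{m-2})$ for $m\le r$. Let $\Delta(\theta)=\Theta(\theta+\alpha)-\Theta(\theta)-\alpha$. The shift $\theta\mapsto\theta+\alpha$ moves $z$ by $\delta\le1/q$ modulo $1$. So Taylor's formula and the equations for $B_1,B_2$ give
$$
G(\Theta)\Delta\approx\frac\delta{q\bar Q}\big(\zeta'(z)+\delta B_3(\Theta_0)\zeta''(z)\big).
$$
By the definition of the potentials,
$$
(V'_{\varphi_+}-V'_\varphi)(\varphi(\Theta))\approx\varphi'(\Theta+\alpha)\Delta(\theta)-\varphi'(\Theta-\alpha)\Delta(\theta-\alpha).
$$
Multiplied by $\varphi'(\Theta)$, the right-hand side is $\approx$ the increment of $G(\Theta)\Delta$ from $\theta-\alpha$ to $\theta$. The equation for $B_3$ therefore yields
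$$
(V'_{\varphi_+}-V'_\varphi)(\varphi(\Theta))\approx\frac{\delta^2}{q\bar Q\bar\chi}\,\frac{\chi}{\varphi'}(\Theta)\,\zeta''(z).
$$
Now apply $\partial_x=(\varphi'(\Theta)\Theta')^{-1}\partial_\theta$ up to $r-1$ times. Terms in which $\chi$ or $\varphi'$ is differentiated gain a factor $[\varphi]^C/q$. The others are bounded using $\chi\varphi'^{-m}\le1$.
\end{proof}

\subsection{Breaking the Circle}
\begin{lemma}\label{Break2}
If $\eta=\eta(\sigma)$ is small, $q$ is large and $[\varphi]\le q^\eta$, there is a smooth $V$ without $\alpha$-circle such that
$$
|\partial^m(V-V_\varphi)|\le C(\log q)^3(\bar Q\bar\chi)^{-1}\delta^2q^{m-2},\qquad0\le m\le r.
$$
\end{lemma}
\begin{proof}
Let $\lambda=\delta(\log q)^{3/2}$ and $P(z)=\cos(2\pi z)/4\pi^2$. Define $V_1$ by
$$
(V_1-V_\varphi)(\varphi(\theta))=\frac{\lambda^2}{q^2\bar Q\bar\chi}\chi(\theta)P(q\theta).
$$
Let $U$ be any potential with $|U|_{C^r}\le q^{-4\sigma-4}$. Then $V_1+U$ obeys the stated bound. All $o(1)$ below refer to $q\to\infty$.

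\emph{Step 1: reduction to a pendulum.} For an orbit $x_l=\varphi(\theta_l)$ of $V_1+U$ put
$$
z_l=q\theta_l-pl,\qquad v_l=q\bar QG(\theta_l)(\theta_{l+1}-\theta_l-\alpha)/\lambda .
$$
Expanding \eqref{Std} as in the previous proof, we find for $|v|\le10$
$$
z_{l+1}=z_l+\delta+\frac{\lambda v_l}{\bar QG(\theta_l)},\qquad v_l=v_{l-1}+\lambda\frac{\chi(\theta_l)}{\bar\chi}P'(z_l)+O\big([\varphi]^C\lambda/q\big),
$$
with errors in $C^1$ of $(z,v)$. During $q$ steps, $pl/q$ runs through all multiples of $1/q$ modulo $1$. Hence both coefficients average to $1+O([\varphi]^C/q)$. Put $\epsilon=q\lambda$. Since $\sigma>1$, we have $\epsilon[\varphi]^C\to0$ for small $\eta$, and the $q$-th iterate is
\begin{equation}\label{Euler}
(z,v)\mapsto(z,v)+\epsilon\,(v,P'(z))+o(\epsilon)\qquad\text{in }C^1(\R\times[-9,9]).
\end{equation}
So over bounded intervals of the time $\epsilon j$, the sequence $(z_{jq},v_{jq})$ follows the pendulum with energy $E=v^2/2-P(z)$. The saddles lie at $z\in\frac12+\Z$; let $E_*$ be their energy.

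\emph{Step 2: a circle must follow the separatrix.} Suppose $V_1+U$ has an $\alpha$-circle. Let $m$ be the largest integer below $1/\delta$ with $pm\equiv-1\bmod q$, and let $J=\lfloor m/q\rfloor$. Then $\epsilon J\sim(\log q)^{3/2}$. The ordering of orbits gives $z_{l+q}>z_l$ and $z_{l+m}<z_l+1$. Fewer than $q$ steps move $z$ by $o(1)$. Hence, if $|v_0|\le8$, the sequence $z_{jq}$ increases and
\begin{equation}\label{Order}
z_0-1-o(1)\le z_{-Jq},\qquad z_{Jq}\le z_0+1+o(1).
\end{equation}
The circle contains a point with $v=0$, since its rotation number is $\alpha$, and a point with $z=1/2$. So the values of $E$ on it form an interval containing $E_*$. For fixed small $c>0$ and large $q$, the value $E_*-c$ is excluded by monotonicity. The value $E_*+c$ is excluded by monotonicity or by \eqref{Order}. Thus $E=E_*+o(1)$ on the circle.

Take an orbit on the circle with $0\le z_0\le1/q$. The only complete pendulum orbit of energy $E_*$ that stays in $0\le z\le1$ is the saddle. By compactness,
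$$
(z_{\pm jq},v_{\pm jq})=(\pm\tfrac12,0)+o(1)\qquad\text{uniformly for }J/4\le j\le3J/4 .
$$

\emph{Step 3: the bump.} If $V_1$ has no $\alpha$-circle we are done. Otherwise let $(x_l)$ be the orbit on it with $\theta_0=0$. The interval $\varphi([0,q^{-2}])$ contains a subinterval of length $q^{-\sigma-4}$ that avoids all $x_l\bmod1$ with $|l|\le qJ$. Take $U\ge0$ supported there, with $\max U=q^{-C_2}$ and $C_2=C_2(\sigma)$ so large that the bound on $|U|_{C^r}$ holds. Suppose $V_1+U$ also has an $\alpha$-circle, and let $(x_l')$ be the orbit on it starting at the maximum of $U$.

Near the saddles the two maps coincide. By \eqref{Euler}, the differences $d^\pm=(z'-z)\pm(v'-v)$ at time $jq$ satisfy
$$
d^\pm_{j+1}=(1\pm\epsilon)d_j^\pm+o(\epsilon)|d_j|,\qquad J/4\le|j|\le3J/4 .
$$
The inequality $|d^+|\ge|d^-|$ propagates forward, and the opposite one propagates backward. In both cases the larger component grows by a factor $1+\epsilon/2$ per step, while remaining $o(1)$. At the times $l=\pm q\lfloor J/2\rfloor$ this forces
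$$
|x'_l-x_l|\le d:=\exp\big(-(\log q)^{3/2}/10\big).
$$
Let $\mathcal A$ be the action of $V_1$ between these times. Exchanging the endpoints of the two segments changes each action by $O(d)$. Minimality of $(x'_l)$, and then of $(x_l)$, gives
$$
\mathcal A(x')+\max U\le\mathcal A(x)+O(d)\le\mathcal A(x')+O(d).
$$
This is false for large $q$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}(ii) for $n=2$}
Keep the convergents whose index is a multiple of a large even number $A$, and relabel them $p_i/q_i$. We choose $A$ so that $q_i^{C_1}\le q_{i+1}^\eta$ for large $i$. Then $\log q_i\asymp\sigma^{Ai}$ and $q_i^2w(q_i)/\delta_i^2\asymp i^{-1/2}$. Fix $t_*$ by $(1-t_*^2)^{-1}=2\sigma^{3A}$. Given $\eps>0$, start at a large index $i_0$ with $\varphi=\Id$ and $D_{i_0}=1$. Apply Lemma \ref{Kick2} repeatedly, with
$$
t_i=\min(t_*,\eps i^{-1/2}D_i),\qquad D_{i+1}=D_i/(1-t_i^2).
$$
By Cauchy--Schwarz, the set $\{\varphi'\ge1/2\}$ has measure at least $1/(4\av{\varphi'^2})$. Hence $\bar Q_i\bar\chi_i\ge c\,\bar Q_i/\av{\varphi_i'^2}\ge cD_i$, and \eqref{Lac} gives $|V_{\varphi_i}|_w\le C\eps$.

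As long as $t_i<t_*$ we have $D_i^{-2}-D_{i+1}^{-2}\ge\eps^2/i$. The harmonic series diverges, so $t_i=t_*$ at some index, and then at all later ones. Consequently $i^{-1/2}D_i/(\log q_i)^3\to\infty$. Lemma \ref{Break2} now provides a smooth $V$ with $|V|_w\le C\eps$ and no $\alpha$-circle.

To pass to a flow, take smooth periodic $\rho_1,\rho_2$ of mean $1$, supported in $(\frac12,1)$ and $(0,\frac12)$ respectively. Let $b(s)=\int_0^s(\rho_1-1)$ and
$$
H=y_1+\tfrac12y_2^2-\rho_2(x_1)V\big(x_2+b(x_1)y_2\big),\qquad h=H+\tfrac12H^2 .
$$
The symplectic change $x_2'=x_2+by_2$, $y_1'=y_1-b'y_2^2/2$ turns $H$ into $y_1'+\rho_1y_2^2/2-\rho_2V(x_2')$. So the return map to $x_1=0$ is \eqref{Std}. For $V=0$, the Hamiltonian $h$ has frequency $\omega=(1,\alpha)$ and positive definite Hessian at $y=(-\alpha^2/2,\alpha)$, which we take as origin. On a ball around that point the perturbation is $O(\eps)$ in $C^w_*$. On an $\omega$-torus of $h$ the first integral $H$ is constant, and $\dot x_1=1+H$ forces $H=0$. Its section $x_1=0$ would then be an $\alpha$-circle. \qed

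\section{Quantitative Estimates for One Change of Variables}\label{Quant}
In this section an integer $N\ge2$ is fixed, and $C$ depends only on $n$ and $N$.

\subsection{Algebraic Set-up}
We use the scaled norms
$$
\|g\|_K=\max_{m\le N}K^{-m}\|\partial^mg\|_{L^2},\qquad|g|_K=\max_{m\le N}K^{-m}|\partial^mg|_{L^\infty}.
$$
They satisfy $\|gg'\|_K\le C\|g\|_K|g'|_K$ and, for $b\ge1$,
\begin{equation}\label{Tail}
\|(1-\Pi_{bK/2})g\|_{bK}\le Cb^{-N}\|g\|_K .
\end{equation}
The numbers $k\cdot\omega$ with $|k|\le K$ are $\delta(2K)$-separated and include $0$. Hence $\sum_{0<|k|\le K}|k\cdot\omega|^{-2}\le4\delta(2K)^{-2}$, and Cauchy--Schwarz gives R\"ussmann's estimate
\begin{equation}\label{Russ}
|\partial^m\nabla_\omega^{-1}\Pi_Kg|_{L^\infty}\le2K^m\delta(2K)^{-1}\|g\|_{L^2},\qquad m\ge0 .
\end{equation}

A \emph{frame} $\Phi=(\varphi,\psi)$ consists of a smooth diffeomorphism $\varphi$ of $\T^n$ homotopic to the identity and a smooth closed form $\psi=c+\nabla S$. Put
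$$
A=\partial\varphi,\qquad W=|A|+|A^{-1}|,\qquad\kappa(\Phi,K)=\max_{2\le m\le N+1}K^{1-m}|A^{-1}\partial^m\varphi|_{L^\infty}.
$$
If $\kappa(\Phi,K)\le1$ and $m\le N$, the chain rule gives the pointwise bounds
\begin{equation}\label{Chain}
\begin{gathered}
|\partial^m(A^{-1})|\le CK^m|A^{-1}|,\qquad|\partial^m(g\circ\varphi)|\le CK^mW^m|g|_K,\\
|\partial^m(g\circ\varphi^{-1})|\circ\varphi\le C|A^{-1}|^m\max_{i\le m}K^{m-i}|\partial^ig| .
\end{gathered}
\end{equation}
The frame defines symplectic coordinates $(\theta,\eta)\mapsto(\varphi,\psi\circ\varphi+A^{-\tr}\eta)$. In these coordinates a Hamiltonian $H$ reads
$$
R^0(\theta)+\big(\omega+R^1(\theta)\big)\cdot\eta+\tfrac12Q(\theta)\eta\cdot\eta+O(|\eta|^3),\qquad Q=A^{-1}H_{yy}(\varphi,\psi\circ\varphi)A^{-\tr}.
$$
We call $R^0,R^1$ the \emph{errors} of the frame; $R^0$ is always taken modulo constants.

A \emph{correction} consists of a closed form $\eta(\theta)$ and a map $v:\T^n\to\R^n$. It has \emph{size $t$ at scale $K$} if $|\partial^mv|\le tK^{m-1}$ for $0\le m\le N+1$. For $t\le1/2$ it produces the frame
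$$
\varphi_+=\varphi\circ(\Id-v)^{-1},\qquad\psi_+=\psi+(A^{-\tr}\eta)\circ\varphi^{-1},\qquad A_+\circ(\Id-v)=A(I-\partial v)^{-1}.
$$
With $Q_s=A^{-1}H_{yy}(\varphi,\psi\circ\varphi+sA^{-\tr}\eta)A^{-\tr}$, the new errors are given by
\begin{equation}\label{NewErr}
\begin{aligned}
R^0_+\circ(\Id-v)&=R^0+(\omega+R^1)\cdot\eta+\int_0^1(1-s)Q_s\eta\cdot\eta\,ds,\\
R^1_+\circ(\Id-v)&=(I-\partial v)\Big(R^1+\int_0^1Q_s\eta\,ds\Big)-\nabla_\omega v .
\end{aligned}
\end{equation}

\subsection{Moments of the Distortion}
A correction of size $t$ may multiply $\sup W$ by $1+O(t)$. The next lemma shows that it changes the moments of $W$ only at second order.

Call a smooth function $F$ on $GL_n^+(\R)$ \emph{temperate of degree $p$} if each derivative at $X=0$ of $X\mapsto F(A(I+X))$, including that of order zero, is $O(W^p)$. Set
$$
\hat F(A,X)=F\big(A(I-X)^{-1}\big)\det(I-X)=F(A)+F_1(A)X+F_2(A,X),
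$$
where $F_1(A)X$ is the linear term. For $|X|\le1/2$ the remainder $F_2$ is $O(W^p|X|^2)$.

\begin{lemma}\label{Dist}
Let $\kappa(\Phi,K)\le\kappa\le1$, and apply a correction of size $t\le1/2$ at scale $K_+=bK\ge K$. Then
$$
\|g\circ(\Id-v)^{-1}\|_{K_+}\le C\|g\|_{K_+},\qquad\sup W_+\le(1+2t)\sup W,\qquad\kappa(\Phi_+,K_+)\le C(t+\kappa/b).
$$
If $F$ is temperate of degree $p$, then
\begin{equation}\label{Mart}
\av{F(A_+)}=\av{F(A)}+\av{F_2(A,\partial v)}+O_F(t\kappa/b)\av{W^p}.
\end{equation}
In particular, if the frame $(\Id,0)$ undergoes corrections with parameters $(t_i,\kappa_i)$, then for each $p\ge1$
\begin{equation}\label{Moment}
\av{W^p}\le C_p\exp\Big(C_p\sum_it_i(t_i+\kappa_i)\Big).
\end{equation}
\end{lemma}
\begin{proof}
The map $\iota=(\Id-v)^{-1}$ has $\partial\iota$ and $(\partial\iota)^{-1}$ bounded, and $|\partial^m\iota|\le CtK_+^{m-1}$ for $2\le m\le N+1$. This gives the first inequality, and the second follows from the formula for $A_+$. Expand $A_+^{-1}\partial^m(\varphi\circ\iota)$ by the Fa\`a di Bruno formula. The term containing the first derivative of $\varphi$ is $(\partial\iota)^{-1}\partial^m\iota$. A term containing $\partial^i\varphi$ with $i\ge2$ is $O(\kappa K^{i-1}K_+^{m-i})$. This gives the third inequality.

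A change of variables shows that $\av{F(A_+)}=\av{\hat F(A,\partial v)}$. Integrate the linear term by parts, using $|v|\le t/K_+$ and $|\partial(F_1(A))|\le C_F\kappa KW^p$. This proves \eqref{Mart}. For \eqref{Moment}, take $F=(|A|^2+|A^{-1}|^2)^{p/2}\asymp W^p$.
\end{proof}

\subsection{Reducing the Errors}
Let $\M\ge2$. We say that $(H,\Phi)$ is \emph{$\M$-controlled at scale $K$} if
\begin{itemize}
\item $\kappa(\Phi,K)\le1$, and $|\omega|$, $|\bar Q^{-1}|$, $\|W\|_{L^{2N+6}}$ are at most $\M$;
\item either $H_{yy}\equiv I$, or else $|D^mH|\le\M K^{m-2}$ for $2\le m\le N+3$ and $|\partial^m\psi|\le K^{m-1}$ for $1\le m\le N$.
\end{itemize}

\begin{lemma}\label{Step}
Let $(H,\Phi)$ be $\M$-controlled at scale $K$. Let $K_+=bK\ge2K$, $0<\delta\le\delta(2K_+)$, $\alpha>0$, and put
$$
\alpha'=K_+\alpha/\delta,\qquad\vartheta=K_+^2\alpha/\delta^2 .
$$
Suppose $\|R^0\|_K\le\alpha$, $\|R^1\|_K\le\alpha'$ and $\vartheta\le\M^{-C}$ with $C$ large enough. Then there is a correction of size $\M^C\vartheta$ at scale $K_+$, with $|\eta|_{K_+}\le\M^C\alpha'$, such that
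$$
\|R^0_+\|_{K_+}\le\M^C(b^{-N}+\vartheta)\alpha,\qquad\|R^1_+\|_{K_+}\le\M^C(b^{-N}+\vartheta)\alpha' .
$$
\end{lemma}
\begin{proof}
By \eqref{Chain}, $\|Q\|_K\le\M^C$. Take
$$
\eta=c-\nabla\nabla_\omega^{-1}\Pi_{K_+/2}R^0,\qquad v=\nabla_\omega^{-1}\Pi_{K_+}(R^1+Q\eta),
$$
with $c\in\R^n$ determined by $\av{R^1+Q\eta}=0$. The bounds on $\eta$ and $v$ follow from \eqref{Russ}. Since $K_+\alpha'=\vartheta\delta\le\M\vartheta$, the chain rule also gives $\|Q_s-Q\|_{K_+}\le\M^C\vartheta$.

The linear terms left in \eqref{NewErr} are $(1-\Pi_{K_+/2})R^0$ and $(1-\Pi_{K_+})(R^1+Q\eta)$. As $\eta$ has degree at most $K_+/2$, we may replace $Q$ by $(1-\Pi_{K_+/2})Q$ in the second one. So \eqref{Tail} bounds them by $\M^Cb^{-N}\alpha$ and $\M^Cb^{-N}\alpha'$. The remaining terms are bounded by $\M^C\alpha'^2=\M^C\vartheta\alpha$ and by $\M^C\vartheta\alpha'$ respectively. Lemma \ref{Dist} takes care of the composition with $(\Id-v)^{-1}$.
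\end{proof}

\section{Existence of Invariant Torus}\label{Exist}
\subsection{The Iteration}
We prove Theorem \ref{Thm1}. Put $N=\lceil L\rceil+1$ and $s=\eps\Sigma(K_0)\le c$. We fix in turn a large $\M=\M(n,N,M)$, a large power of two $b\ge2^{N+2}$, a large $C_1$, and a small $c$. Set
\begin{gather*}
K_j=b^jK_0,\qquad H_j=h_0+f_{K_j},\qquad\delta_j=\delta(2K_{j+1}),\\
\alpha_j=C_1\eps w(K_j),\qquad\alpha_j'=K_{j+1}\alpha_j/\delta_j,\qquad\vartheta_j=K_{j+1}^2\alpha_j/\delta_j^2 .
\end{gather*}
The symbol $\lesssim$ allows constants that depend on $\M,b,C_1$ but not on $c$. By \eqref{Weight}, $\vartheta_j\lesssim\eps a(2K_{j+1})$, hence $\sum\vartheta_j^2\lesssim s^2$.

We construct frames $\Phi_j$ such that $(H_j,\Phi_j)$ is $\M$-controlled at scale $K_j$, with errors at most $\alpha_j,\alpha_j'$ in $\|\cdot\|_{K_j}$. Start from $\Phi_0=(\Id,0)$. Its errors are trigonometric polynomials of degree $O(K_0)$. By \eqref{Small}, \eqref{Smooth} and Poincar\'e's inequality, their $L^2$ norms are $O(\eps w(K_0))$ and $O(\eps K_0w(K_0))$. Since $\delta_0\le M$, the bounds hold for large $C_1$.

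Given $\Phi_j$, Lemma \ref{Step} yields $\Phi_{j+1}$ by a correction of size $t_j\lesssim\vartheta_j$. We check that the new frame is controlled; the same argument covers $\Phi_0$.

\emph{Distortion.} The numbers $\kappa_j=\kappa(\Phi_j,K_j)$ satisfy $\kappa_{j+1}\le Ct_j+\kappa_j/2$. Hence $\sum(t_j^2+\kappa_j^2)\lesssim s^2$, and this sum is at most $1$ for small $c$. Thus $\kappa_{j+1}\le1$ and $\sup W_{j+1}\le C2^j$. By \eqref{Moment}, $\av{W_{j+1}^p}\le C_p$ for every $p$. Since $\av A=I$, formula \eqref{Mart} with $F=|A|^2$ gives
\begin{equation}\label{H1}
\|A_{j+1}-I\|_{L^2}^2=\av{|A_{j+1}|^2}-n\lesssim s^2 .
\end{equation}

\emph{Increments.} By Dirichlet's theorem, $\alpha'_j=\vartheta_j\delta_j/K_{j+1}\lesssim\vartheta_jK_{j+1}^{-2}$. Using \eqref{Chain} and $b\ge2^{N+2}$, we obtain for $m\le N$
\begin{equation}\label{Incr}
|\partial^m(\psi_{j+1}-\psi_j)|\lesssim s2^{-j}K_{j+1}^{m-1},\qquad|\varphi_{j+1}-\varphi_j|+|\varphi_{j+1}^{-1}-\varphi_j^{-1}|\lesssim s2^{-j}.
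\end{equation}
This gives the required bounds on $\psi_{j+1}$. Those on $H_{j+1}$ follow from $|f|_{C^3}\le M$.

\emph{Twist.} By \eqref{Smooth}, $|D^2(h-H_{j+1})|\le C\eps a(K_{j+1})\delta(K_{j+1})^2\lesssim s$. Together with \eqref{H1}, \eqref{Incr} and the moment bounds, this shows that $\bar Q_{j+1}$ is within $\lesssim s$ of $\av{\partial_y^2h(\cdot,0)}$. So $|\bar Q_{j+1}^{-1}|\le2M$.

It remains to bound the errors. We have $\alpha_j\le C_wb^L\alpha_{j+1}$, $\alpha'_j\le C_wb^L\alpha'_{j+1}$ and $N\ge L+1$. For $b$ large and $\vartheta_j\le b^{-N}$, the errors of $\Phi_{j+1}$ for $H_j$ are therefore at most $\alpha_{j+1}/2$ and $\alpha_{j+1}'/2$. By \eqref{Smooth} and \eqref{Chain}, passing to $H_{j+1}$ adds at most $C\M^C\eps w(K_j)$ and $C\M^C\eps K_{j+1}w(K_j)$. For large $C_1$ these are again at most $\alpha_{j+1}/2$ and $\alpha'_{j+1}/2$. This closes the induction.

\subsection{Proof of Theorem \ref{Thm1} and Theorem \ref{Thm3}(i)}\label{Limit}
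By \eqref{Incr}, $\varphi_j$ converges uniformly to a homeomorphism $\varphi$, and $\psi_j$ converges in $C^1$ to a closed form $\psi$ with $|\psi|_{C^1}\lesssim s$. We have $R^0_j\to0$ and $A_jR^1_j\to0$ in $L^1$. Hence
$$
h(x,\psi(x))=\text{const},\qquad\nabla_\omega\varphi=h_y(\varphi,\psi\circ\varphi).
$$
Differentiating the first identity and using the symmetry of $\partial\psi$, we get $\nabla_\omega(\psi\circ\varphi)=-h_x(\varphi,\psi\circ\varphi)$. So $u=(\varphi,\psi\circ\varphi)$ is an $\omega$-torus.

The estimate on $u-\zeta_0$ follows from \eqref{H1} and \eqref{Incr}. The moment bounds give $u\in W^{1,p}$. They also bound the densities of $(\varphi_j)_*d\theta$ and $(\varphi_j^{-1})_*dx$ in $L^2$, so both limit measures are absolutely continuous. If $\sum a(2^j)<\infty$, then $\sum t_j<\infty$. In that case $\sup W_j$ is bounded and $|A_{j+1}-A_j|=O(t_j)$, so $\varphi$ is a $C^1$ diffeomorphism. Theorem \ref{Thm1} is proved.

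For the weight of Theorem \ref{Thm3}, $a(2^j)^2\asymp(2^{j\sigma}\delta(2^j))^{-4}(\log(j+3))^{-2\beta}$. Group the indices according to $2^i\le\log(j+3)<2^{i+1}$. Lemma \ref{Upper} gives $\Sigma^2\le C\gamma^4\sum_i2^{i(n-1-2\beta)}$, which proves Theorem \ref{Thm3}(i). \qed

\section{Degeneration and Destruction of Invariant Torus}\label{Sharp}
Throughout this section $\omega$ satisfies \eqref{Dio} and the Hamiltonian is $h_V$. Thus $Q_s=Q=A^{-1}A^{-\tr}$, and $|\bar Q^{-1}|\le C\av{|A|^2}$ by Cauchy--Schwarz. Put
$$
\sigma'=\sigma+L,\qquad g(\lambda)=\max(\lambda^{1/2},\lambda^{\sigma'}),\qquad\chi=(1+|A^{-1}|^2)^{-N/2},
$$
where $N\ge4\sigma'+6$ is fixed. Fix $c_0\in(0,1]$, and call $k\in\Z^n\setminus\{0\}$ a \emph{peak} if
\begin{equation}\label{Peak}
\delta(\lambda|k|)\,g(\lambda)\ge c_0|k\cdot\omega|\qquad\text{for all }\lambda\ge1/|k| .
\end{equation}
We write $a_k=|k|^2w(|k|)/(k\cdot\omega)^2$. Constants may now depend on $\omega,\sigma,w,c_0,N$.

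\subsection{A Single Resonance}
The next lemma inserts a pendulum at a peak $k$. It is the counterpart of Lemma \ref{Kick2}.

\begin{lemma}\label{Kick}
Let $k$ be a peak and $0<t\le1/6$. Put $K=|k|$, $\delta=k\cdot\omega$, $\alpha=t\delta^2/K^2$ and $\alpha'=t|\delta|/K$. Let $(h_V,\Phi)$ be $\M$-controlled at scale $\rho^3K\ge1$, where $\rho\le\M^{-C}$ with $C$ large enough, and let $\kappa=\kappa(\Phi,\rho^3K)$. Set
$$
\nu=\bar Qk,\qquad\mu=k\cdot\nu,\qquad P=\nu k^\tr/\mu .
$$
Suppose $\|R^0\|_K\le\rho\alpha$, $\|R^1\|_K\le\rho\alpha'$ and $|P|\le2$. Then there are a smooth $V_+-V$ and a correction of size $3t$ at scale $K$, with $|\eta|_K\le\M^C\alpha'$, such that:
\begin{itemize}
\item[(i)] $|\partial^m(V_+-V)|\le Ct\delta^2(\mu\bar\chi)^{-1}K^m$ for $m\le N$;
\item[(ii)] the errors of $\Phi_+$ for $h_{V_+}$ are at most $\M^C\rho\alpha$ and $\M^C\rho\alpha'$ in $\|\cdot\|_K$;
\item[(iii)] for $F$ temperate of degree $p$,
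$$
\av{F(A_+)}=\Big\langle\oint\hat F(A,t\cos z\,P)\,dz\Big\rangle+O_F\big(\M^C\rho\,t(t+\kappa)\big)\av{W^p}.
$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $z=k\cdot\theta$ and $Y=(1-t\cos z)^{-1}$. Define
$$
\U=\frac{\delta^2}{2\mu}\,\frac\chi{\bar\chi}\,(Y^2-1),\qquad V_+=V+\U\circ\varphi^{-1},\qquad\eta_0=\frac\delta\mu(Y-1)k,\qquad v_0=\frac{t\sin z}\mu\nu .
$$
Since $|\partial^m\chi|\le CK^m\chi$ and $\chi|A^{-1}|^m\le1$, assertion (i) follows from \eqref{Chain}. We have $\partial v_0=t\cos z\,P$ and $P\nu=\nu$. Direct computation gives
\begin{equation}\label{Resid}
\begin{aligned}
\omega\cdot\eta_0+\tfrac12Q\eta_0\cdot\eta_0-\U&=\frac{\delta^2}{2\mu}\Big[\Big(\frac{Qk\cdot k}\mu-1\Big)(Y-1)^2-\Big(\frac\chi{\bar\chi}-1\Big)(Y^2-1)\Big],\\
(I-\partial v_0)Q\eta_0-\nabla_\omega v_0&=\frac\delta\mu(Y-1)(I-t\cos z\,P)(Q-\bar Q)k .
\end{aligned}
\end{equation}
Here $\mu\ge K^2/\M$ and $\bar\chi\ge\M^{-C}$. So after division by $\alpha$ and $\alpha'$, the right-hand sides are finite sums of products $\xi(\theta)Z(z)$, where $\av\xi=0$, $\|\xi\|_{\rho^3K}\le\M^C$, and $Z$ has bounded derivatives.

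Put $\xi^\sharp=\nabla_\omega^{-1}\Pi_{\rho^2K}\xi$. By \eqref{Russ} and \eqref{Peak}, $|\partial^m\xi^\sharp|\le\M^C\rho K^m/|\delta|$. With \eqref{Tail} we obtain
$$
\|\nabla_\omega(\xi^\sharp Z)-\xi Z\|_K=\|\delta\xi^\sharp Z'-Z(1-\Pi_{\rho^2K})\xi\|_K\le\M^C\rho .
$$
Take $\eta=\eta_0-\alpha\nabla\sum\xi^\sharp Z$ and $v=v_0+\alpha'\sum\xi^\sharp Z$, where the sums come from the first and second line of \eqref{Resid} respectively. Then
$$
|\eta-\eta_0|_K\le\M^C\rho\alpha',\qquad|\partial^m(v-v_0)|\le\M^C\rho tK^{m-1}\quad(m\le N+1).
$$
As $\alpha'^2=t\alpha$, substitution in \eqref{NewErr} proves (ii).

For (iii) use \eqref{Mart} with $b=\rho^{-3}$. Replacing $\partial v$ by $\partial v_0$ in $F_2$ costs $O(\M^C\rho t^2)\av{W^p}$. Averaging $F_2(A,t\cos z\,P)$ in $z$ costs $O(\rho^3t^2)\av{W^p}$, by one integration by parts in the direction $k$.
\end{proof}

\subsection{Accumulating Distortion}
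In higher dimension the distortions are matrices and do not commute. We control them by using only resonances that point in almost the same direction.

\begin{proposition}\label{Ampl}
There are $d_*,t_*,C_*>0$ with the following property. Let $\mathcal C$ be the closed cone of vectors at angle at most $d_*$ from a unit vector $e_*$, and let $k_1,k_2,\dots\in\mathcal C$ be peaks. For $\eps>0$ put $T_0=0$, $|k_0|=1$ and
$$
t_j=\min\big(t_*,\eps a_{k_j}e^{T_{j-1}/2}\big),\qquad T_j=T_{j-1}+t_j^2 .
$$
Assume
\begin{equation}\label{Sep}
|k_j|\ge e^{C_*(1+T_{j-1})}|k_{j-1}| .
\end{equation}
Then there are smooth $V_j$ with $|V_j|_w\le C\eps$ such that for every $K'\ge|k_j|$ the Hamiltonian $h_{V_j}$ has a frame with
$$
\kappa(\Phi,K')\le1,\qquad W\le C^j,\qquad\|R^0\|_{K'}+\|R^1\|_{K'}\le e^{C(1+T_j)}(|k_j|/K')^{N/2}.
$$
With $\lambda=\bar Qe_*\cdot e_*$, this frame also satisfies
\begin{equation}\label{Gain}
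\lambda\bar\chi\ge ce^{T_j/2},\qquad\tfrac12I\le\bar Q\le2\lambda I,\qquad\det\bar Q\le C\lambda^{3/2},\qquad\bar Qe\cdot e\ge\tfrac12\lambda|e|^2\quad(e\in\mathcal C).
\end{equation}
\end{proposition}
\begin{proof}
Start from $V_0=0$ and the frame $(\Id,0)$. At stage $j$ we use
$$
\M=e^{C_0(1+T_{j-1})},\qquad\rho_j=e^{-C_1(1+T_{j-1})}.
$$
The constants are chosen in the order $d_*,t_*$, then $C_0$, $C_1$, $C_*$. Write $K_j,\delta_j,\alpha_j,\alpha_j'$ for the quantities attached to $(k_j,t_j)$ in Lemma \ref{Kick}. The following four steps form a single induction on $j$.

\emph{Step 1: description of a stage.} Apply Lemma \ref{Kick} at $k_j$, which defines $V_j$. Then keep $V_j$ fixed and apply Lemma \ref{Step} at the scales $b^iK_j$, $i\ge0$. Here $b$ is a large power of $\M$, and the parameters in that lemma are
$$
\alpha=\M^C\rho_j\alpha_jb^{-(N-1)i},\qquad\delta=c_0|\delta_j|(2b^{i+1})^{-\sigma'}.
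$$
This $\delta$ is admissible by \eqref{Peak}. We get $\vartheta\le\M^C\rho_jt_jb^{-i}\le b^{-N}$ for large $C_1$. So each step improves the error bounds by the factor $b^{-(N-1)}$, as required to continue. The $i$-th of these corrections has size at most $\M^C\rho_jt_j2^{-i}\le t_j2^{-i}$. Stopping at the last scale not exceeding $K'$, we obtain
\begin{equation}\label{Relax}
\|R^0\|_{K'}/\alpha_j+\|R^1\|_{K'}/\alpha'_j\le\M^C(K_j/K')^{N/2}.
\end{equation}

To begin the next stage take $K'=\rho_{j+1}^3K_{j+1}$. Note that $\alpha_j=\min(t_*\delta_j^2K_j^{-2},\eps w(K_j)e^{T_{j-1}/2})$. By \eqref{Weight} and \eqref{Peak}, both $\alpha_{j+1}/\alpha_j$ and $\alpha'_{j+1}/\alpha'_j$ are therefore at least $c(K_j/K_{j+1})^{2\sigma'+2}$. Since $N/2\ge2\sigma'+3$, \eqref{Relax} and \eqref{Sep} give the error bounds needed in Lemma \ref{Kick} when $C_*$ is large.

\emph{Step 2: control of the moments.} By Lemma \ref{Dist}, $W\le C^j$. All values of $\kappa$ produced at stage $j$ are at most $\kappa_j:=Ct_j+\kappa_{j-1}/2$, where $\kappa_0=0$. For small $t_*$ we have
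$$
\kappa_j\le1,\qquad\sum_{i\le j}\kappa_i^2\le CT_j,\qquad\sum_je^{-T_{j-1}}\kappa_j^2\le C .
$$
By \eqref{Moment}, $\av{W^p}\le e^{C_p(1+T_{j-1})}$ throughout stage $j$, with $C_p$ independent of $C_0$. This fixes $C_0$, so that all frames are $\M$-controlled. By Lemma \ref{Kick}(iii) and \eqref{Mart}, the whole stage transforms the mean of a temperate function according to
\begin{equation}\label{Markov}
\av{F(A)}\longmapsto\Big\langle\oint F\big(A(I-sP_j)^{-1}\big)(1-s)\,dz\Big\rangle+\mathrm{err}_j,\qquad s=t_j\cos z .
\end{equation}
Here $|\mathrm{err}_j|\le\M^{C_F}\rho_j\kappa_j^2$. We use only finitely many $F$, so for large $C_1$ we have $\sum_j|\mathrm{err}_j|\le d_*$.

\emph{Step 3: growth of $\bar Q$.} For $F=A^{-1}A^{-\tr}$, \eqref{Markov} reads
$$
\bar Q\longmapsto\bar Q+\tfrac32t_j^2\,\nu_j\nu_j^\tr/\mu_j+\mathrm{err}_j .
$$
Thus $\bar Q=I+E+\sum_ic_i\nu_i\nu_i^\tr$ with $|E|\le d_*$ and $c_i>0$. The cone of angle $3d_*$ around $e_*$ is convex and contains $(I+E)k_j$. By induction it contains every $\nu_j=\bar Qk_j$. It follows that $P_j=P_*+O(d_*)$, where $P_*=e_*e_*^\tr$, and that $\bar Qe\cdot e'=(1+O(d_*))\lambda$ for unit vectors $e,e'\in\mathcal C$. This gives $|P_j|\le2$ and the second and fourth parts of \eqref{Gain}.

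Up to summable errors, a stage multiplies $\lambda$ by $1+(\frac32+O(d_*))t_j^2$ and $\det\bar Q$ by $1+\frac32t_j^2$. For small $d_*,t_*$ we conclude that
$$
\log\lambda\ge1.4\,T_j-C,\qquad\log\det\bar Q\le1.5\,T_j+C .
$$

\emph{Step 4: lower bound for $\bar\chi$.} Choose a smooth convex $\phi$ with $\phi(x)=0$ near $-\infty$, $\phi(x)=x$ near $+\infty$, and $\phi''\le1/(2N)$. For a matrix $B\ne0$ put
$$
\Lambda(B)=|(I-P_*)B|\exp\phi\Big(\log\frac{|P_*B|}{|(I-P_*)B|}\Big).
$$
This extends to a smooth function on $\{B\ne0\}$, homogeneous of degree one and comparable to $|B|$. The second derivative of $s\mapsto\Lambda((I-sP_*)B)$ at $0$ equals $(\phi''+\phi'^2-\phi')\Lambda(B)\le\Lambda(B)/(2N)$. By Taylor's formula and compactness, for small $d_*,t_*$,
$$
\oint\Lambda\big((I-sP_j)B\big)dz\le\Big(1+\frac{t_j^2}{2N}\Big)\Lambda(B),\qquad-\oint\log(1-s)\,dz\le\frac{t_j^2}3 .
$$
The measure $dm=\det A\,d\theta$ has mass one when $d\theta$ is normalized. Apply \eqref{Markov} to $\Lambda(A^{-1})\det A$ and to $\det A\log\det A$. This gives
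$$
\int|A^{-1}|\,dm\le Ce^{T_j/(2N)},\qquad\int\log\det A\,dm\le T_j/3+C .
$$
Two applications of Jensen's inequality yield
$$
\log\bar\chi\ge\int(\log\chi-\log\det A)\,dm\ge-T_j/2-T_j/3-C .
$$
As $1.4-\frac56>\frac12$, the proof of \eqref{Gain} is complete.

Finally, \eqref{Gain} at stage $j-1$ and Lemma \ref{Kick}(i) give $|\partial^m(V_j-V_{j-1})|\le C\eps w(K_j)K_j^m$. By \eqref{Lac}, $|V_j|_w\le C\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
By Remark \ref{Rem}, (a) implies (b) and (c). We assume $\Sigma=\infty$ and disprove both.

\emph{Choice of the peaks.} Given $K=2^i$, let $k\neq0$ minimize $|k\cdot\omega|g(|k|/K)$. The minimum exists because $\sigma'>\sigma$, and it is at most $\delta(K)$. Since $g$ is increasing and submultiplicative, $k$ is a peak with $c_0=1$. By \eqref{Weight},
$$
a(K)\le Ca_k\min(|k|/K,K/|k|)^{1/2}.
$$
In each dyadic shell that contains peaks, keep one with the largest $a_k$. The last inequality shows that $\sum a_k^2=\infty$ over these. The sum still diverges over those lying in a suitable cone $\mathcal C$.

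We select the $k_j$ among them as follows. While $T\in[l,l+1)$, $l\in\mathbb N$, we use successive peaks whose shell index lies in one residue class modulo a large integer. We choose a class with divergent sum and start far enough out. Then \eqref{Sep} holds, and $T$ reaches $l+1$ after finitely many steps. Hence $T_j\to\infty$.

\emph{The limit torus.} The $V_j$ converge in $C^2$ to some $V$ with $|V|_w\le C\eps$. Let $(\varphi_j,\psi_j)$ be the frame at the start of stage $j$. By \eqref{Peak} and Dirichlet's theorem, $|\delta_j|\le C/K_j$. So stage $j$ changes $\varphi^{\pm1}$ in $C^0$, and $\psi$ in $C^1$, by at most $C^j\M^C/K_j$. By \eqref{Sep} this is summable if $C_*$ is large. As in Subsection \ref{Limit}, the limit is an $\omega$-torus of $h_V$.

It is unique up to translation of $\theta$. Indeed, let $\tilde\psi=\tilde c+\nabla\tilde S$ be another one, and let $E,\tilde E$ be the two energies. Integrate
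$$
\tilde E-E=(\omega+\psi)\cdot(\tilde\psi-\psi)+\tfrac12|\tilde\psi-\psi|^2
$$
against the invariant measure of the first torus. The first term on the right gives $\omega\cdot(\tilde c-c)$. Exchange the roles of the tori and add. Since the measures have full support, $\tilde\psi=\psi$. Then $\varphi^{-1}\circ\tilde\varphi$ commutes with a minimal linear flow, so it is a translation.

\emph{Singularity.} Apply \eqref{Markov} to $|A|^2$ and to $\sqrt{\det A}$. Up to $\mathrm{err}_j$, the first mean increases by
$$
\av{|AP_j|^2}\oint\frac{s^2}{1-s}\,dz\ge t_j^2/4,
$$
where we used $\av A=I$. The second is multiplied by $\oint\sqrt{1-s}\,dz\le1-ct_j^2$. Hence $\av{|A_j|^2}\to\infty$ and $\av{\sqrt{\det A_j}}\to0$.

Now $\varphi=\varphi_j\circ\Psi_j$ with $|\Psi_j-\Id|\le C/K_j$, while $\kappa(\Phi_j,\rho_j^3K_j)\le1$ and $\rho_j\to0$. With $r_j=1/(\rho_jK_j)\to0$ it follows that
$$
\varphi(\theta+x)-\varphi(\theta)=A_j(\theta)\big(x+o(r_j)\big)\qquad\text{uniformly for }|x|\le r_j .
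$$
So the difference quotients of $\varphi$ are unbounded in $L^2$, and $\varphi\notin H^1$. Also $|\varphi(B(\theta,r_j))|\le C\det A_j(\theta)\,|B(\theta,r_j)|$. By Fatou's lemma and Lebesgue's differentiation theorem, the measure $E\mapsto|\varphi(E)|$ is singular. Then so is the invariant measure. \qed

\subsection{A Double Resonance}
For $n\ge3$ we break the torus with two independent resonances, one of which serves as a time variable. For small $\tau>0$ let $0\le\rho_\tau\le1/\tau$ be a smooth function on $\T$, supported in $[-\tau,\tau]$ and with integral $1$. Put
$$
U(z_1,z_2)=3(1+\cos z_1)\rho_\tau(z_2),\qquad r=\lceil\sigma\rceil+n+1 .
$$

\begin{lemma}\label{Pulse}
Fix $\tau$ small enough, and let $\sigma>1$. Consider a sequence of smooth potentials $V$, frames, numbers $K\to\infty$ and vectors $k^1,k^2\in\Z^n$. Put $\delta=k^2\cdot\omega$ and $\mu=\bar Qk^1\cdot k^1$. Suppose
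\begin{gather*}
\sup W=K^{o(1)},\qquad|Q|_{C^r}+|\chi|_{C^r}\le K^{1/4},\qquad|R^0|_{C^2}+|R^1|_{C^2}\le K^{-2\sigma-3},\\
|k^1|=K^{1+o(1)},\qquad|k^1\cdot\omega|\le\delta=K^{-\sigma+o(1)},\qquad\bar Qk^2\cdot k^2=o(\mu).
\end{gather*}
Let $\U=\delta^2(\mu\bar\chi)^{-1}\chi\,U(k^1\cdot\theta,k^2\cdot\theta)$. Then $h_{V+\U\circ\varphi^{-1}}$ has no $\omega$-torus for large $K$.
\end{lemma}
\begin{proof}
Suppose there is one along a subsequence. In the coordinates of the frame it is the graph of a continuous closed form $\eta$, with mean $c$, on which
$$
R^0+(\omega+R^1)\cdot\eta+\tfrac12Q\eta\cdot\eta-\U=E .
$$
In this proof the constants $C$ do not depend on $\tau$.

\emph{Step 1: the limit system.} For a base point $\theta_0$ introduce the time $s=\delta t$ and the variables $(\xi,J)$ given by
$$
\theta=\theta_0+\omega t+\mu^{-1/2}\bar Q^{1/2}\xi,\qquad\eta=\delta\mu^{-1/2}\bar Q^{-1/2}J .
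$$
Then $z_a=k^a\cdot\theta=k^a\cdot\theta_0+(k^a\cdot\omega/\delta)s+n_a\cdot\xi$ for $a=1,2$, where $|n_1|=1$ and $n_2\to0$. For $|\xi|+|J|=K^{o(1)}$ the new Hamiltonian is
$$
\tfrac12\tilde Q(s)J\cdot J-\tilde\chi(s)U(z_1,z_2)+O(K^{-1/2})\qquad\text{in }C^2_{\xi,J}.
$$
Here $\tilde Q=\bar Q^{-1/2}Q\bar Q^{-1/2}$ and $\tilde\chi=\chi/\bar\chi$ are evaluated at $\theta_0+\omega s/\delta$. Both are of size $K^{o(1)}$. By \eqref{Dio} and the $C^r$ bound, the primitives $G_1=\int_0^s(\tilde Q-I)$ and $G_2=\int_0^s(\tilde\chi-1)$ are $O(K^{-1/2})$.

The substitution $(\xi,J)\mapsto(\xi-G_1J,\,J-G_2\nabla_\xi U)$ is $C^1$-close to the identity. It replaces $\tilde Q,\tilde\chi$ by $I,1$ in the equations of motion, up to $o(1)$ in $C^1$. So along a subsequence the flows converge, locally in $C^1$ of the initial data, to the flow of
\begin{equation}\label{LimSys}
\tfrac12|J|^2-U(z_1^0+\Omega s+n_1\cdot\xi,\ z_2^0+s),\qquad|\Omega|\le1 .
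\end{equation}

\emph{Step 2: a point of moderate momentum.} Let $m$ be the invariant probability on the torus. Its rotation vector is $\omega$, so $\int\eta\cdot\dot\theta\,dm=c\cdot\omega$. Integrating the energy relation against $m$, and then against $d\theta$, gives
$$
E=c\cdot\omega+\int\big(R^0-\U-\tfrac12Q\eta\cdot\eta\big)dm,\qquad E\ge c\cdot\omega+\av{R^0-\U-\tfrac12Q^{-1}R^1\cdot R^1}.
$$
Since $0\le U\le6/\tau$, we get $\mu\delta^{-2}\int Q\eta\cdot\eta\,dm\le C/\tau$. By invariance of $m$, some orbit on the torus obeys the same bound on average over $0\le s\le1$. Along it $|J|\le K^{o(1)}$ at some time. By the equations of motion, $\xi$, $J$ and $dJ/ds$ are then of size $K^{o(1)}$ on $[0,1]$, if $\theta_0$ is its initial point. An integration by parts gives
$$
\int_0^1|J|^2ds=\int_0^1\tilde QJ\cdot J\,ds+o(1)\le C/\tau .
$$
So $|J|\le C\tau^{-1/2}$ at some point of the torus. In \eqref{LimSys}, $J$ changes by at most $3$ during a time $2\pi$. Following the orbit, we may thus choose $\theta_0$ so that $z_2^0=0$ and the torus has $|J|\le C\tau^{-1/2}$ at $s=0$, $\xi=0$.

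\emph{Step 3: a point at the maximum of $U$.} The torus is a graph $J=\nabla_\xi S(s,\xi)$, where $S$ is a $C^1$ solution of the Hamilton--Jacobi equation. By Fenchel's inequality, the increment of $S$ along a curve is at most its action, with equality for orbits on the torus.

We have $|\partial_\xi^2U|\le3/\tau$. So over a time $s_0=\sqrt\tau/10$ the flow of \eqref{LimSys} has a generating function, the action between two endpoints, with Hessian at most $C\tau^{-1/2}$. By Step 1 and the inverse function theorem, the true flows have generating functions on bounded sets, and these converge in $C^2$.

Use them on $[-s_0,0]$ and on $[0,s_0]$, keeping the outer endpoint on the orbit through $\xi=0$. This bounds $S(0,\xi)-S(0,0)$ from above and from below, and gives
$$
|S(0,\xi)-S(0,0)|\le C\tau^{-1/2},\qquad|\xi|\le4 .
$$
Choose $\xi_*$ with $|\xi_*|\le\pi$ and $z_1^0+n_1\cdot\xi_*\in2\pi\Z$. Maximize $S(0,\xi)-C'\tau^{-1/2}|\xi-\xi_*|^2$ over $|\xi|\le4$, with $C'$ large. The maximum is attained within $1/10$ of $\xi_*$, and there $|J|\le C\tau^{-1/2}$.

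\emph{Step 4: contradiction.} The orbit through this point minimizes the action. Cut $[-1,1]$ into intervals shorter than $s_0$. The sum of the generating functions has a non-negative Hessian with respect to the interior nodes, and this passes to the limit. Therefore a limit orbit has non-negative second variation:
$$
\int_{-1}^1\big(\dot\zeta^2-3\cos z_1(s)\,\rho_\tau(s)\,\zeta^2\big)ds\ge0\qquad\text{whenever }\zeta(\pm1)=0 .
$$
But $|z_1(s)|\le1/10+C\sqrt\tau\le1/5$ modulo $2\pi$ for $|s|\le\tau$. For $\zeta=1-|s|$ the integral is at most $2-3(1-\tau)^2\cos(1/5)<0$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}(ii) for $n\ge3$}
It suffices to treat $\beta=(n-1)/2$. Take $\omega$, $K_m$ and the sets of resonances $\mathcal R_m$ from Lemma \ref{Lower}; we call $m$ the \emph{level}. By \eqref{Dio}, all resonances are peaks for a suitable $c_0$, and $a_k\asymp m^{-(n-1)/2}$ on $\mathcal R_m$. We take $N$ large depending on $n$ and $\sigma$.

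\emph{Step 1: amplification.} Keep only the large levels in a sparse arithmetic progression. Then all resonances kept before level $m$ have length at most $K_m^{1/(16r)}$, and still $\sum a_k^2\asymp\sum1/m=\infty$. Choose a cone $\mathcal C$ over which this sum diverges, and list the resonances in it by increasing length as $k_1,k_2,\dots$. At level $m$ we have $T_j\le j\le Cm^{n-1}$. So \eqref{Sep} holds, and Proposition \ref{Ampl} applies.

Call a level \emph{occupied} if it contains $N_m\ge1$ of the $k_j$. Let $T^{(m)}$ be the value of $T$ on entering it, and put $X_m=m^{1-n}e^{T^{(m)}}$. We claim that $X_m$ is unbounded over the occupied levels. If not, then $t_j^2\ge cX_m$ at level $m$, and $T$ increases there by $\Delta T\ge cN_mm^{1-n}e^{T^{(m)}}$. Also $N_mm^{1-n}\le C/m\le Ce^{-T^{(m)}/(n-1)}$. Hence
$$
\sum_ja_{k_j}^2\le C\sum_mN_mm^{1-n}\le C\sum_m\min(\Delta T,1)e^{-T^{(m)}/(n-1)}<\infty,
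$$
a contradiction.

From now on $m$ runs through occupied levels with $X_m\to\infty$, and $K=K_m$. Take the potential reached before level $m$, with its frame at scale $K'=K^{1/(8r)}$. Since $e^{Cm^{n-1}}=K^{o(1)}$, the first line of hypotheses in Lemma \ref{Pulse} holds for large $N$, by \eqref{Chain} and Sobolev embedding.

By \eqref{Gain}, $\lambda\to\infty$, and the second largest eigenvalue of $\bar Q$ is $O(\lambda^{1/2})$. Along a subsequence, therefore, $\bar Q/\lambda\to\nu\nu^\tr$ for a vector $\nu$ with $\nu\cdot e\ne0$ for all unit $e\in\mathcal C$.

\emph{Step 2: choice of $k^1,k^2$.} Let $b_1,\dots,b_{n-1}$ be the resonances of Lemma \ref{Lower}(i). Along a further subsequence, the $b_i/K$ converge to independent vectors $\hat b_i$, and $K^\sigma b_i\cdot\omega\to\Omega_i\ne0$. Put $\hat\nu_i=\hat b_i\cdot\nu$.

Take $k\in\mathcal R_m\cap\mathcal C$ and write $k/|k|=\sum x_ib_i/K$. The coefficients are bounded. A limit point $x\in\R^{n-1}$ satisfies $x\cdot\hat\nu\ne0$. It also satisfies $x\cdot\Omega=0$, because $K^{\sigma+1}|k\cdot\omega|/|k|\le C(K/|k|)^{\sigma+1}\to0$. Thus $\hat\nu$ and $\Omega$ are linearly independent.

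Fix $l^1\in\Z^{n-1}$ with $l^1\cdot\hat\nu\ne0$. There are $l^2\in\Z^{n-1}$ with $l^2\cdot\hat\nu$ arbitrarily small and $l^2\cdot\Omega>|l^1\cdot\Omega|+1$. To find them, take lattice points close to a distant part of a ray on which $x\cdot\hat\nu=0<x\cdot\Omega$. Set $k^a=\sum_il^a_ib_i$, and let $l^2$ vary with $m$ so that $l^2\cdot\hat\nu\to0$. If it varies slowly enough, the second line of hypotheses in Lemma \ref{Pulse} holds too.

\emph{Step 3: conclusion.} By \eqref{Chain} and \eqref{Gain}, for $i\le N$,
$$
|\partial^i(\U\circ\varphi^{-1})|\le C(l^2)K^{i-2\sigma-2}(\lambda\bar\chi)^{-1}\le C(l^2)X_m^{-1/2}w(K)K^i .
$$
If $l^2$ varies slowly enough, then $|\U\circ\varphi^{-1}|_w\to0$. For large $m$ we have obtained a smooth potential $V$ with $|V|_w\le C\eps$ such that $h_V$ has no $\omega$-torus. \qed

\appendix
\section{Counting Resonances}\label{Count}
Let $\sigma>n-1$. We show that a frequency satisfying \eqref{Dio} nearly attains this bound at no more than about $(\log\log K)^{n-1}$ dyadic scales below $K$, and that this count is attained.

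For a subgroup $\Gamma\subset\Z^n$ of rank $d\ge1$, let $\det\Gamma$ be its covolume and $\omega_\Gamma$ the projection of $\omega$ on its span. Define $K_\Gamma$ by $K_\Gamma^{d-1-\sigma}=|\omega_\Gamma|\det\Gamma$. Suppose $\Gamma$ contains $d$ independent vectors with $|k|\le X$ and $|k\cdot\omega|\le Y$. Contracting their exterior product with $\omega$ gives
\begin{equation}\label{Wedge}
K_\Gamma^{d-1-\sigma}\le dX^{d-1}Y .
\end{equation}
By Minkowski's theorem, $\Gamma$ has a non-zero vector of length at most $X=C(\det\Gamma)^{1/d}$. If \eqref{Dio} holds with $\gamma=1$, then $X^{-\sigma}\le X|\omega_\Gamma|$, that is,
\begin{equation}\label{Covol}
\det\Gamma\ge cK_\Gamma^d .
\end{equation}

\begin{lemma}\label{Upper}
Under \eqref{Dio}, for $R\ge2$,
$$
\sum_{0\le j\le R}\big(2^{j\sigma}\delta(2^j)\big)^{-4}\le C(n,\sigma)\gamma^4(\log R)^{n-1}.
$$
\end{lemma}
\begin{proof}
Rescale $\omega$ so that $\gamma=1$. Let $\delta_\Gamma$ be defined like $\delta$ with $k\in\Gamma$, with $\min\emptyset=\infty$. Put $r_\Gamma(j)=(2^{j\sigma}\delta_\Gamma(2^j))^{-4}\le1$. We prove by induction on $d$ that the sum of $r_\Gamma$ over any interval of length at most $R$ is at most $C(\log R)^{d-1}$. For $d=1$ the series is geometric.

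Let $d\ge2$ and write $2^j=K_\Gamma2^x$. By \eqref{Covol}, the vectors of $\Gamma$ shorter than $cK_\Gamma$ generate a subgroup of lower rank. So induction covers the range $x\le-x_0$, for a large constant $x_0$. The range $|x|\le x_0$ contributes $O(1)$.

Split $x\ge x_0$ into windows $[y,(1+\eta)y]$, with $\eta>0$ so small that $(n-1)(1+\eta)+\eta<\sigma$. By \eqref{Wedge}, the vectors of $\Gamma$ with
$$
|k|\le K_\Gamma2^{(1+\eta)y},\qquad|k\cdot\omega|\le K_\Gamma^{-\sigma}2^{-(\sigma-\eta)y}
$$
generate a subgroup $\Gamma'$ of lower rank. In the window, either $r_\Gamma(j)=r_{\Gamma'}(j)$ or $r_\Gamma(j)\le2^{-4\eta y}$. Each window thus contributes at most $C(\log R)^{d-2}$. Only $O(\log R)$ windows meet the interval.
\end{proof}

Call $k\ne0$ a \emph{resonance} if $|k\cdot\omega|\le C|k|^{-\sigma}$, for a fixed large constant $C$.

\begin{lemma}\label{Lower}
Let $n\ge3$. There are $\omega$ satisfying \eqref{Dio} and numbers $K_m$ with $\log K_m\asymp(\sigma-n+2)^m$ such that, for large $m$:
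\begin{itemize}
\item[(i)] there are resonances $b_1,\dots,b_{n-1}$ with $|b_i|\asymp K_m$ and $|b_1\wedge\dots\wedge b_{n-1}|\asymp K_m^{n-1}$;
\item[(ii)] their span contains a set $\mathcal R_m$ of $\asymp m^{n-2}$ resonances of length $K_m^{1+o(1)}$. These lengths exceed $e^{m^n}K_m$, and any two differ by a factor at least $e^{m^n}$.
\end{itemize}
\end{lemma}
\begin{proof}
An \emph{$n$-system} on $[q_0,\infty)$ is a continuous piecewise linear map $(P_1,\dots,P_n)$ with the following properties.
\begin{itemize}
\item $0\le P_1\le\dots\le P_n$ and $\sum P_i(q)=q$.
\item On each linear piece one component has slope $1$ and the others are constant.
\item If the rising component changes at $q$ from $P_i$ to $P_{i'}$ with $i<i'$, then $P_i(q)=\dots=P_{i'}(q)$.
\end{itemize}
Let $L_i(q)$ be the logarithm of the $i$-th successive minimum of $\{|x|\le1,\ |x\cdot\omega|\le e^{-q}\}$ with respect to $\Z^n$. Roy's theorem (\cite{Roy15}; see \cite[Theorem 4.2]{Roy16}) states that for every $n$-system there is $\omega\ne0$ such that all $L_i-P_i$ are bounded.

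Put $Z=(\sigma+1)P_1-q$. We define a procedure $\mathsf P_d(R)$. It starts from $P_1=\dots=P_d$ and $Z\ge d$, and raises each of these $d$ components by $R$. For $d=1$ it simply raises $P_1$. For $d\ge2$ it repeats the following round until done: raise $P_d$ by $r$, the smaller of $Z-d+1$ and the remaining height, and then run $\mathsf P_{d-1}(r)$.

A round increases $Z$ by $(\sigma+1-d)r>0$. So the procedure is well defined, and $Z\ge1$ throughout. If it starts with $Z=d$, its complete rounds have $r=(\sigma-d+2)^i$, $i=0,1,\dots$, and each of them calls $\mathsf P_{d-1}$ with $Z=d-1$.

Run $\mathsf P_n(\infty)$ from equal components with $Z=n$. This defines an $n$-system, and hence $\omega$. The bound $L_1(q)\ge q/(\sigma+1)-C$ implies \eqref{Dio}. Whenever $Z\le n$ and $P_1=\dots=P_d=x$, there are $d$ independent vectors with $|k|\le Ce^x$ and $|k\cdot\omega|\le Ce^{-\sigma x}$. They are resonances, of length $\asymp e^x$ by \eqref{Dio}.

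Let $\log K_m$ be the value of $P_1$ at the start of round $m$. That round calls $\mathsf P_{n-1}(R)$ with $Z=n-1$ and $R=(\sigma-n+2)^m\asymp\log K_m$. This gives the $b_i$. The lower bound for their exterior product follows from \eqref{Wedge} and \eqref{Covol}.

Within this call keep the $\asymp\log R$ rounds with $R^{1/3}\le r\le R^{1/2}$. Make the same selection inside each call $\mathsf P_{d}(r)$ so obtained, down to $d=2$. We end with $\asymp m^{n-2}$ calls of $\mathsf P_1$ with $Z=1$, and each gives a resonance. Their starting heights are $R^{3^{-n}}$-separated and lie between $\log K_m+cR^{1/3}$ and $\log K_m+CR^{1/2}$. This proves the assertions on lengths. Finally, \eqref{Wedge} for $\Gamma=\Z^n$ and $\sigma>n-1$ show that each of these resonances lies in the span of the $b_i$.
\end{proof}

\end{document}
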